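# When Continuations Get Resumed: The Exact Power of Effect Handlers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine what simply typed effect handlers compute in the absence of recursion. They define exactly the provably total functions of $\Pi^1_1\text{-}\mathsf{CA}_0$, with each level of nesting in operation types contributing one inductive definition. If every continuation is resumed at most once, they define exactly the provably total functions of Peano arithmetic, whatever the types. Multi-shot handlers thus compute functions that no one-shot program computes. We then show that MSO model checking is decidable for *arbitrary* handlers, provided that the types of recursive functions mention no handled operation. This holds although the finite refinement property fails, and no decision procedure is provably total in $\Pi^1_1\text{-}\mathsf{CA}_0$. Finally, type checking is undecidable for the behavioral system HEB of Catozi, Dal Lago and Sekiyama.

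## 1 Introduction

*Effect handlers*, proposed by Plotkin and Pretnar in 2009 [22], let a program interpret its own effects by capturing the continuation of each operation and resuming it at will. They add something substantial to a simply typed language. Higher-order model checking (HOMC) is decidable for finitary PCF and all of monadic second-order logic (MSO) [20]. For HEPCF, its extension with handlers, even reachability is undecidable [10]. Later work recovered decidability by restricting handlers until they can be translated away [11, 23, 24].

Catozi, Dal Lago and Sekiyama [7] recently asked what lies behind this jump in expressiveness. They introduced an intersection type system, HEBI, and observed that one HEPCF type can have infinitely many refinements in it. They also proposed a behavioral system, HEB, whose types have only finitely many.

This leaves the size of the jump unknown. With recursion, HEPCF is Turing complete, which hides the contribution of the handlers. Without recursion all programs terminate [16], and we can ask which functions they compute. A question of language design is closely related. Some languages allow a continuation to be resumed many times, while others, such as OCaml 5, are *one-shot*. What does the restriction cost? The strongest evidence we know of is asymptotic: generic counting takes time $O(2^n)$ with multi-shot handlers and $\Omega(n2^n)$ with one-shot handlers [14].

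We answer both questions exactly. The *rank* of a program measures how deeply operations are nested inside the result types of other operations. Each entry below names the theory whose provably total functions are precisely those computed by the corresponding recursion-free programs.

| | rank $0$ | rank $\le k$ | any rank |
|---|---|---|---|
| one-shot | $\mathsf{PA}$ | $\mathsf{PA}$ | $\mathsf{PA}$ |
| multi-shot | $\mathsf{PA}$ | $\mathsf{ID}_k$ | $\Pi^1_1\text{-}\mathsf{CA}_0$ |

Here $\mathsf{PA}$ is Peano arithmetic and $\mathsf{ID}_k$ is the theory of $k$-times iterated inductive definitions. The theory $\Pi^1_1\text{-}\mathsf{CA}_0$ is the strongest of the five standard systems of reverse mathematics.

Our contributions are the following.

- The characterization of multi-shot handlers, rank by rank (Section 4).
- The collapse of all ranks to $\mathsf{PA}$ for one-shot programs, and more generally whenever the number of resumptions has a $\mathsf{PA}$-provably total bound. This is our main technical result, and rests on a reducibility argument carried out along a single run (Section 5).
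- A decidable fragment of HOMC that restricts recursion and leaves handlers unrestricted, together with a lower bound on its cost (Section 6).
- The undecidability of type checking for HEB, which refutes a conjecture of [7] for unannotated terms (Section 7).

Sections 2 and 3 give an overview and the preliminaries. Two verifications are deferred to the Appendix.

## 2 A High-Level View

A thunk that performs an operation $\mathsf{tick}$ exactly $n$ times can stand for the number $n$, and a handler for $\mathsf{tick}$ is then an iterator [10]. Call the type of such thunks $\mathsf{Nat}$.

Now take two operations, $\mathsf{s}$ and $\mathsf{l}$, where $\mathsf{l}$ expects an answer of type $\mathsf{Nat}$. A thunk over them is an ordinal notation. Returning means $0$, and performing $\mathsf s$ means taking a successor. Performing $\mathsf l$, and continuing as $\alpha_n$ on answer $n$, means $\sup_n\alpha_n$. Sequential composition is ordinal addition, so the handler

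$$\mathsf{return}(x)\mapsto \mathsf s(1;y.\mathsf{return}\,1),\qquad \mathsf s(x;r)\mapsto \mathsf{let}\ z=r\,1\ \mathsf{in}\ r\,1,\qquad \mathsf l(x;r)\mapsto \mathsf l(1;y.\,r\,y)$$

turns $\alpha$ into $2^\alpha$. Iterating it on $\omega+1$ produces ordinals cofinal in $\varepsilon_0$. Another handler converts an ordinal into a fast-growing function, by answering each $\mathsf l$ with the current value of a counter. An operation whose answers are themselves ordinals yields the next number class, and so on. This is the source of the second row of the table.

The clause for $\mathsf s$ mentions $r$ only twice. When the handler is nested, however, the outer continuation contains pending calls to the inner one, and duplicating it multiplies them. We shall prove that something of this kind is unavoidable.

To see why, recall that a termination proof for a handler goes by induction on the tree of the handled computation. This tree may branch infinitely, and its well-foundedness is then not an arithmetical notion. In a one-shot *run*, however, a handler sees only one branch. We therefore define reducibility for the moments of a hypothetical infinite run. Induction on a tree then becomes induction on the length of a branch, which is available in $\mathsf{PA}$.

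For model checking, the key observation is that a function whose type mentions no handled operation cannot feed one to a handler. If all recursive functions are of this kind, they can be treated as opaque constants while every handler is evaluated away.

## 3 Effect Handlers, With and Without Recursion

*Terms.* We use the calculus of [7]. Values and computations are as follows, with $i$ a positive integer.

$$v,w::= i\mid x\mid\lambda x.t\mid\mathsf{fix}\,x.v$$
$$t,u,s::=v\,w\mid\mathsf{return}\,v\mid\sigma(v;y.t)\mid\mathsf{let}\ x=t\ \mathsf{in}\ u\mid\mathsf{with}\ h\ \mathsf{handle}\ t\mid\mathsf{case}(v;t_1,\dots,t_n)$$

A handler $h$ has a clause $\mathsf{return}(x)\mapsto t_{\mathsf{ret}}$ and finitely many clauses $\sigma(x;r)\mapsto t_\sigma$, for distinct operations $\sigma$. A *frame* $F$ is either $\mathsf{let}\ x=\diamond\ \mathsf{in}\ u$ or $\mathsf{with}\ h\ \mathsf{handle}\ \diamond$. An *evaluation context* $K$ is a composition of frames.

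*Operational semantics.* Reduction $\to$ is the closure of the following rules under evaluation contexts, and $\twoheadrightarrow$ is its reflexive and transitive closure.

$$\begin{array}{ll}
(\beta)&(\lambda x.t)\,v\to t[v/x]\\
(\text{fix})&(\mathsf{fix}\,x.v)\,w\to v[\mathsf{fix}\,x.v/x]\,w\\
(\text{case})&\mathsf{case}(i;t_1,\dots,t_n)\to t_i\quad(i\le n)\\
(\text{let-ret})&\mathsf{let}\ x=\mathsf{return}\,v\ \mathsf{in}\ u\to u[v/x]\\
(\text{let-ef})&\mathsf{let}\ x=\sigma(v;y.s)\ \mathsf{in}\ u\to\sigma(v;y.\mathsf{let}\ x=s\ \mathsf{in}\ u)\\
(\text{hdl-ret})&\mathsf{with}\ h\ \mathsf{handle}\ \mathsf{return}\,v\to t_{\mathsf{ret}}[v/x]\\
(\text{hdl-ef})&\mathsf{with}\ h\ \mathsf{handle}\ \sigma(v;y.s)\to t_\sigma[v/x,\ (\lambda y.\mathsf{with}\ h\ \mathsf{handle}\ s)/r]
\end{array}$$

Reduction is deterministic. Computations of the form $\mathsf{return}\,v$ or $\sigma(v;y.s)$ are called *results*, and do not reduce.

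*Simple types.* Value types are $L,M,N::=\mathbf n\mid M\to U$, where the base type $\mathbf n$ contains $1,\dots,n$. Computation types are $U::=M\,!\,E$. The *effect context* $E$ assigns types $\sigma:L\rightsquigarrow N$ to finitely many operations. Types are finite expressions.

The typing rules of HEPCF are the usual ones, and we recall those involving effects.

- If $v::M$, then $\mathsf{return}\,v::M!E$ for any $E$. The two computations in a $\mathsf{let}$ share their effect context.
- $\sigma(v;y.t)::M!E$ if $\sigma:L\rightsquigarrow N$ is in $E$, $v::L$, and $t::M!E$ under $y::N$.
- $\mathsf{with}\ h\ \mathsf{handle}\ t::U$ if $t::M!E$ and $h$ has clauses for exactly the operations of $E$. Here $t_{\mathsf{ret}}::U$ under $x::M$, and for each $\sigma:L\rightsquigarrow N$ in $E$ we require $t_\sigma::U$ under $x::L$ and $r::N\to U$.

We write $\mathsf{HEPCF}^-$ for the fragment without $\mathsf{fix}$. Except in Section 7, terms come with a typing derivation. For $t::M!\emptyset$ and $u$ of any type, we abbreviate

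$$\mathsf{do}\ x=t\ \mathsf{in}\ u\quad:=\quad\mathsf{with}\ \{\mathsf{return}(x)\mapsto u\}\ \mathsf{handle}\ t .$$

Every value type has a closed inhabitant $d$, which is $1$ or has the form $\lambda x.\mathsf{return}\,d'$.

**Definition 3.1 (Rank).** Base types have rank $0$, and $\mathrm{rk}(M\to U)=\max(\mathrm{rk}\,M,\mathrm{rk}\,U)$. The rank of $M!E$ is the least number which is at least $\mathrm{rk}\,M$ and which, for each $\sigma:L\rightsquigarrow N$ in $E$, is at least $\mathrm{rk}\,L$ and, if $N$ is a function type, at least $\mathrm{rk}\,N+1$. The rank of a term is the largest rank of a type in its derivation.

*Programs.* Let $\mathsf{Tick}=\mathbf 1!\{\mathsf{tick}:\mathbf 1\rightsquigarrow\mathbf 1\}$ and $\mathsf{Nat}=\mathbf 1\to\mathsf{Tick}$. The numeral $\bar n$ is $\lambda z.e_n$, where $e_0=\mathsf{return}\,1$ and $e_{n+1}=\mathsf{tick}(1;y.e_n)$.

A *program* is a closed $\mathsf{HEPCF}^-$ value $P::\mathsf{Nat}\to\mathsf{Tick}$. Its *run on $n$* is the reduction sequence starting from

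$$\mathsf{with}\ \{\mathsf{return}(x)\mapsto\mathsf{return}\,x,\ \ \mathsf{tick}(x;r)\mapsto r\,1\}\ \mathsf{handle}\ P\,\bar n .$$

The output is the number of (hdl-ef) steps taken in the empty context, that is, the number of ticks performed by $P\,\bar n$. All runs are finite (Theorem 4.5), so $P$ *computes* a function $\mathbb N\to\mathbb N$.

*Theories.* Let $\mathsf{ID}_0=\mathsf{PA}$. The theory $\mathsf{ID}_{k+1}$ extends $\mathsf{ID}_k$ with a least fixed point for every formula $\varphi(x,X)$ over the language of $\mathsf{ID}_k$ in which $X$ occurs positively. All induction principles apply to all formulas of the extended language. A function is *provably total* in a theory if it is computed by an algorithm whose termination on all inputs the theory proves.

The calculus $\mathsf T_k$ is the simply typed $\lambda$-calculus with products over base types $\Omega_0,\dots,\Omega_k$. The type $\Omega_0$ is $\mathbb N$. For $j\ge1$, the type $\Omega_j$ consists of the well-founded trees generated from a leaf by constructors $\sup_i:(\Omega_i\to\Omega_j)\to\Omega_j$, for $i<j$. Each base type has its constructors and an iterator into every type. Recursors and destructors are then definable by pairing. Terms are interpreted in the full set-theoretic type hierarchy, and $\mathsf T_0$ is Gödel's $\mathsf T$.

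We use two classical results.

**Fact 3.2** ([13] for $k=0$; [2, Sections 2 and 6], see also [6, 15, 27]). Every function provably total in $\mathsf{ID}_k$ is denoted by a closed term of $\mathsf T_k$ of type $\Omega_0\to\Omega_0$.

**Fact 3.3** ([6]). A function is provably total in $\Pi^1_1\text{-}\mathsf{CA}_0$ if and only if it is provably total in some $\mathsf{ID}_k$. Each $\mathsf{ID}_{k+1}$ has strictly more provably total functions than $\mathsf{ID}_k$.

## 4 Handlers and Inductive Definitions

### 4.1 Trees as Thunks

We translate the types of $\mathsf T_k$ as follows, for $j\ge1$.

$$\Omega_0^*=\mathsf{Nat}\qquad\qquad \Omega_j^*=\mathbf 1\to\mathbf 1!\{\mathsf{sup}_i:\mathbf 1\rightsquigarrow\Omega_i^*\mid i<j\}$$
$$(\tau\to\tau')^*=\tau^*\to\tau'^*!\emptyset\qquad\qquad(\tau\times\tau')^*=\mathbf 1\to\tau'^*!\{\mathsf{fst}:\tau^*\rightsquigarrow\mathbf 1\}$$

The type $\Omega_j^*$ has rank $j$, and the other two constructions do not raise ranks.

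We next define when a closed value *realizes* an element of a type, written $v\Vdash a$. At base types, $v\Vdash\alpha$ means $v\,1\Vdash\alpha$, where for computations we use recursion on $\alpha$:

- $t$ realizes $0$, or a leaf, if $t\twoheadrightarrow\mathsf{return}\,1$;
- $t\Vdash n+1$ if $t\twoheadrightarrow\mathsf{tick}(1;y.s)$ and $s[1/y]\Vdash n$;
- $t\Vdash\sup_i g$ if $t\twoheadrightarrow\mathsf{sup}_i(1;y.s)$ and $s[w/y]\Vdash g(b)$ whenever $w\Vdash b$.

A pair $(a,b)$ is realized by $\lambda z.\mathsf{fst}(v;y.\mathsf{return}\,w)$, where $v\Vdash a$ and $w\Vdash b$. A function $f$ is realized by $v$ if, whenever $w\Vdash a$, we have $v\,w\twoheadrightarrow\mathsf{return}\,v'$ with $v'\Vdash f(a)$.

**Lemma 4.1 (Realizability).** Let $A$ be a closed term of $\mathsf T_k$ of type $\tau$, denoting $a$. There is an $\mathsf{HEPCF}^-$ computation $A^*::\tau^*!\emptyset$ of rank at most $k$ such that $A^*\twoheadrightarrow\mathsf{return}\,v$ with $v\Vdash a$.

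*Proof.* Use the call-by-value translation
$$x^*=\mathsf{return}\,x,\qquad(\lambda x.A)^*=\mathsf{return}\,\lambda x.A^*,\qquad(A\,B)^*=\mathsf{let}\ f=A^*\ \mathsf{in}\ \mathsf{let}\ x=B^*\ \mathsf{in}\ f\,x.$$
By induction on open terms, with realizers substituted for variables, it suffices to realize the constants. We describe each constant applied to realizers of its arguments.

Zero and the leaves are realized by $\lambda z.\mathsf{return}\,1$. The successor of $u$ is $\lambda z.\mathsf{tick}(1;y.u\,1)$, and $\sup_i g$ is
$$\lambda z.\mathsf{sup}_i(1;y.\ \mathsf{do}\ u=g\,y\ \mathsf{in}\ u\,1).$$
These are correct by definition, as is pairing.

The projections and iterators, applied to $u$, are $\mathsf{with}\ h\ \mathsf{handle}\ u\,1$ for the following handlers.

$$\begin{array}{lll}
\text{first projection}&\mathsf{return}(x)\mapsto\mathsf{return}\,d&\mathsf{fst}(x;r)\mapsto\mathsf{return}\,x\\
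\text{second projection}&\mathsf{return}(x)\mapsto\mathsf{return}\,x&\mathsf{fst}(x;r)\mapsto r\,1\\
\text{iterator on }\Omega_0&\mathsf{return}(x)\mapsto\mathsf{return}\,a&\mathsf{tick}(x;r)\mapsto\mathsf{let}\ z=r\,1\ \mathsf{in}\ f\,z\\
\text{iterator on }\Omega_j&\mathsf{return}(x)\mapsto\mathsf{return}\,a&\mathsf{sup}_i(x;r)\mapsto f_i\,r\quad(i<j)
\end{array}$$

The projections are immediate. For the iterator on $\Omega_j$, let $a$ and $f_i$ realize $\hat a$ and $\hat f_i$. Let $I$ be the function with $I(\text{leaf})=\hat a$ and $I(\sup_i g)=\hat f_i(I\circ g)$. We show by induction on $\alpha$ that, if $t\Vdash\alpha$, then $\mathsf{with}\ h\ \mathsf{handle}\ t$ returns a realizer of $I(\alpha)$.

This is clear for the leaf. If $\alpha=\sup_i g$, the term reduces to $f_i\,\kappa$ with $\kappa=\lambda y.\mathsf{with}\ h\ \mathsf{handle}\ s$. By the induction hypothesis, $\kappa\Vdash I\circ g$, which gives the claim. The iterator on $\Omega_0$ is treated in the same way. ∎

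### 4.2 Reducibility

We need Tait's method [26] twice, so we isolate what it requires.

**Definition 4.2 (Reducibility Family).** A reducibility family assigns a set $[\![T]\!]$ of closed terms, not necessarily typed, to each type $T$ in a finite collection closed under subexpressions. We require
$$[\![\mathbf n]\!]=\{1,\dots,n\},\qquad[\![M\to U]\!]=\{v\mid\forall w\in[\![M]\!].\ v\,w\in[\![U]\!]\},$$
together with the following conditions.

- **(R1)** A (β) or (case) redex is in $[\![U]\!]$ if its contractum is.
- **(R2)** If $v\in[\![M]\!]$, then $\mathsf{return}\,v\in[\![M!E]\!]$.
- **(R3)** Let $\sigma:L\rightsquigarrow N$ be in $E$. If $v\in[\![L]\!]$ and $s[w/y]\in[\![M!E]\!]$ for all $w\in[\![N]\!]$, then $\sigma(v;y.s)\in[\![M!E]\!]$.
- **(R4)** If $t\in[\![M!E]\!]$ and $u[v/x]\in[\![M'!E]\!]$ for all $v\in[\![M]\!]$, then $\mathsf{let}\ x=t\ \mathsf{in}\ u\in[\![M'!E]\!]$.
- **(R5)** Suppose $t\in[\![M!E]\!]$ and $t_{\mathsf{ret}}[v/x]\in[\![U]\!]$ for all $v\in[\![M]\!]$. Suppose also that $t_\sigma[v/x,\kappa/r]\in[\![U]\!]$ for all $\sigma:L\rightsquigarrow N$ in $E$, all $v\in[\![L]\!]$ and all $\kappa\in[\![N\to U]\!]$. Then $\mathsf{with}\ h\ \mathsf{handle}\ t\in[\![U]\!]$.

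**Lemma 4.3 (Fundamental Lemma).** Fix a program $P$. Let $\mathcal S$ be one of the theories $\mathsf{ID}_k$, and suppose that the sets $[\![T]\!]$ are given by formulas of $\mathcal S$, possibly with parameters. Then $\mathcal S$ proves the following: if these sets form a reducibility family, the initial term of each run of $P$ is in $[\![\mathbf 1!\emptyset]\!]$.

*Proof.* Consider the derivation of that initial term, with a variable of type $\mathsf{Nat}$ in place of $\bar n$. For each of its finitely many judgements $\Delta\vdash t::T$, we prove in $\mathcal S$ that $t\theta\in[\![T]\!]$ for all $\theta$ such that $\theta(x)\in[\![\Delta(x)]\!]$ for every $x$.

We proceed from the leaves to the root. Variables, integers and applications follow from the definitions at value types. Abstraction and $\mathsf{case}$ use (R1), and the other four rules use (R2)–(R5). Finally, $e_n\in[\![\mathsf{Tick}]\!]$ by induction on $n$, using (R2) and (R3). Hence $\bar n\in[\![\mathsf{Nat}]\!]$ by (R1). ∎

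**Lemma 4.4 (Tree Reducibility).** For any finite collection of types of rank at most $k$, there are formulas which, provably in $\mathsf{ID}_k$, define a reducibility family in which every reducible computation reduces to a result.

*Proof.* We define $[\![T]\!]$ by induction on $T$, as a formula of $\mathsf{ID}_{\mathrm{rk}\,T}$. Value types are prescribed, so let $U=M!E$.

Call $t$ *ready* if $t\twoheadrightarrow\mathsf{return}\,v$ with $v\in[\![M]\!]$, or if $t\twoheadrightarrow\sigma(v;y.s)$ with $\sigma:L\rightsquigarrow N$ in $E$ and $v\in[\![L]\!]$. Whenever $t\twoheadrightarrow\sigma(v;y.s)$ with $\sigma:L\rightsquigarrow N$ in $E$, the *children* of $t$ are the terms $s[w/y]$ for $w\in[\![N]\!]$. Let $\mathrm{Acc}$ be the least set that contains $t$ as soon as it contains all children of $t$. We put $t$ in $[\![U]\!]$ if $t\in\mathrm{Acc}$ and all descendants of $t$, including $t$, are ready.

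The set $\mathrm{Acc}$ depends only on the *result* types $N$ in $E$. If all of them are base types, each term has finitely many children. Then $\mathrm{Acc}(t)$ says that the sequences of successive children starting at $t$ have bounded length. This is arithmetical, and $\mathsf{PA}$ proves its closure and induction principles. Otherwise every $N$ has rank smaller than $\mathrm{rk}\,U$, so $\mathrm{Acc}$ is an inductive definition of $\mathsf{ID}_{\mathrm{rk}\,U}$. In both cases $[\![U]\!]$ is a formula of $\mathsf{ID}_{\mathrm{rk}\,U}$.

Thus $t\in[\![U]\!]$ if and only if $t$ is ready and all its children are in $[\![U]\!]$, and we may argue by induction along children. Membership depends only on the result to which $t$ reduces. This gives (R1)–(R3).

For (R4) and (R5), let $F$ be the frame in question, and use induction on $t\in[\![M!E]\!]$. If $t\twoheadrightarrow\mathsf{return}\,v$, then $F\langle t\rangle$ reduces to $u[v/x]$ or $t_{\mathsf{ret}}[v/x]$, which is reducible by assumption.

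Suppose instead that $t\twoheadrightarrow\sigma(v;y.s)$. By the induction hypothesis, $F\langle s[w/y]\rangle$ is reducible for all $w\in[\![N]\!]$. If $F$ is a let-frame, then $F\langle t\rangle\twoheadrightarrow\sigma(v;y.F\langle s\rangle)$, and (R3) applies. If $F$ is a handler frame, then $\kappa=\lambda y.F\langle s\rangle$ is in $[\![N\to U]\!]$ by (R1). Since $F\langle t\rangle\twoheadrightarrow t_\sigma[v/x,\kappa/r]$, we are done. ∎

### 4.3 The Characterization

**Theorem 4.5 (Multi-Shot Handlers).** The programs of rank at most $k$ compute exactly the provably total functions of $\mathsf{ID}_k$. Programs of arbitrary rank compute exactly the provably total functions of $\Pi^1_1\text{-}\mathsf{CA}_0$.

*Proof.* If $P$ has rank at most $k$, then $\mathsf{ID}_k$ proves that all its runs are finite, by Lemmas 4.3 and 4.4. So the function computed by $P$ is provably total.

Conversely, let $f$ be provably total in $\mathsf{ID}_k$, and take a term $A$ denoting it by Fact 3.2. Put
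$$P=\lambda x.\ \mathsf{do}\ u=(\mathsf{let}\ g=A^*\ \mathsf{in}\ g\,x)\ \mathsf{in}\ u\,1.$$
Since $\bar n\Vdash n$, Lemma 4.1 gives $P\,\bar n\Vdash f(n)$. Hence the run on $n$ outputs $f(n)$. The second statement follows from Fact 3.3. ∎

**Corollary 4.6.** The rank hierarchy is strict. The termination of all $\mathsf{HEPCF}^-$ computations is not provable in $\Pi^1_1\text{-}\mathsf{CA}_0$.

*Proof.* Strictness is Fact 3.3. Enumerate the programs primitive recursively as $P_0,P_1,\dots$, and let $P_e$ compute $f_e$. If termination were provable, then $e\mapsto f_e(e)+1$ would be provably total, and hence equal to some $f_e$. ∎

## 5 Bounded Resumption

Consider a run $t_0\to t_1\to\cdots$, in which step $m$ leads from $t_m$ to $t_{m+1}$. If step $m$ uses (hdl-ef), we tag the abstraction it substitutes for $r$ with $m$, and call it $\kappa_m$. Tags are part of terms but do not affect reduction. Since $\kappa_m$ is closed, later steps may copy or erase it but never alter it. A step *resumes* $\kappa_m$ if it contracts a redex $\kappa_m\,w$.

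**Definition 5.1.** Let $g:\mathbb N\to\mathbb N$. A run on $n$ is *$g$-shot* if each $\kappa_m$ is resumed at most $g(n+m)$ times. A program is $g$-shot if all its runs are. *One-shot* is the case $g=1$.

This condition is dynamic, like the check performed by OCaml. It is therefore met by every static discipline that guarantees affine use of continuations.

Fix a program $P$ and a function $g$ provably total in $\mathsf{PA}$. In Sections 5.1 and 5.2 we reason inside $\mathsf{PA}$, with $n$ as a parameter, under the assumption that *the run of $P$ on $n$ is infinite and $g$-shot*.

### 5.1 Points of a Run

A *point* is a pair $p=(m,K)$ such that $t_m=K\langle t\rangle$ for some $t$, called the *term* of $p$. If this term has the form $F\langle t'\rangle$, we write $p^\downarrow$ for the point $(m,K\langle F\rangle)$.

Suppose that the term $t$ of $(m,K)$ is not a result. Then step $m$ takes place inside $t$. Indeed, the only evaluation position strictly inside a redex holds a result. So $(m+1,K)$ is again a point, and its term is the reduct of $t$.

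We say that $(m,K)$ *continues as* $(m',K)$ if $m\le m'$ and none of the points $(\ell,K)$ with $m\le\ell<m'$ has a result as its term. If moreover the term of $(m',K)$ is a result, then $(m,K)$ *delivers* that result at time $m'$.

Suppose that $p=(m,K)$ delivers $\sigma(v;y.s)$ at time $m'$. Since the run does not stop, this operation is handled. Hence
$$K=K_0\langle\mathsf{with}\ h\ \mathsf{handle}\ J\rangle,$$
where $J$ consists of $j\ge0$ let-frames. After $j$ steps (let-ef), step $m'+j$ creates
$$\kappa_{m'+j}=\lambda y.\mathsf{with}\ h\ \mathsf{handle}\ J\langle s\rangle .$$
Whenever $t_\ell=K'\langle\kappa_{m'+j}\,w\rangle$, the pair $(\ell+1,K'\langle\mathsf{with}\ h\ \mathsf{handle}\ J\rangle)$ is a point with term $s[w/y]$. We call it a *$w$-successor* of $p$. Points that deliver no operation have no successors.

Two properties follow. If $p$ continues as $p'$, then both deliver the same result, if any, and have the same successors. Moreover, since the run is $g$-shot, *every point has finitely many successors*.

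**Lemma 5.2 (Frames).** Let $p=(m,K)$ have term $F\langle t\rangle$, and let $p^\downarrow$ deliver a result $\rho$ at time $m'$. Then $p$ continues as $(m'+1,K)$, whose term is the contractum of $F\langle\rho\rangle$. If $\rho=\sigma(v;y.s)$, the following also hold.

1. If $F$ is a let-frame, then $p$ delivers $\sigma(v;y.F\langle s\rangle)$. Each $w$-successor $q$ of $p$ has term $F\langle s[w/y]\rangle$, and $q^\downarrow$ is a $w$-successor of $p^\downarrow$.
2. If $F$ is a handler frame, then each point with term $\kappa_{m'}\,w$ continues as a point $q$ with term $F\langle s[w/y]\rangle$, and $q^\downarrow$ is a $w$-successor of $p^\downarrow$.

*Proof.* From time $m$ to time $m'$, the term at $K$ has the form $F\langle\cdot\rangle$, so it is not a result. Step $m'$ contracts $F\langle\rho\rangle$. This proves the first claim.

For (1), write $K=K_0\langle\mathsf{with}\ h\ \mathsf{handle}\ J\rangle$ with $j$ let-frames in $J$. The operations delivered by $p$ and $p^\downarrow$ are both captured at step $m'+1+j$, in the continuation $\lambda y.\mathsf{with}\ h\ \mathsf{handle}\ J\langle F\langle s\rangle\rangle$. Each resumption of it yields one successor of $p$ and one of $p^\downarrow$, and their contexts differ by $F$.

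For (2), the operation delivered by $p^\downarrow$ is captured at step $m'$, in $\kappa_{m'}=\lambda y.F\langle s\rangle$. A point $(\ell,K')$ with term $\kappa_{m'}\,w$ continues as $q=(\ell+1,K')$. The point $q^\downarrow$ is a $w$-successor of $p^\downarrow$ by definition. ∎

### 5.2 Reducibility Along a Run

We define sets $[\![T]\!]$ of closed, possibly tagged terms by induction on $T$. Value types are treated as in Definition 4.2. Let $U=M!E$.

- A point is *$U$-ready* if it delivers $\mathsf{return}\,v$ with $v\in[\![M]\!]$, or delivers $\sigma(v;y.s)$ with $\sigma:L\rightsquigarrow N$ in $E$ and $v\in[\![L]\!]$.
- If $p$ delivers an operation $\sigma:L\rightsquigarrow N$ of $E$, its *$U$-children* are its $w$-successors with $w\in[\![N]\!]$.
- A point $p$ is *$U$-good* if the sequences of successive $U$-children starting at $p$ have bounded length, and all points on them, including $p$, are $U$-ready. The least bound is the *height* of $p$.
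- The set $[\![U]\!]$ consists of the computations $t$ such that every point with term $t$ is $U$-good.

All quantifiers range over numbers, terms, points or finite sequences. Thus each $[\![T]\!]$ is given by an arithmetical formula, *whatever the rank of $T$*.

The children of a good point are good and have smaller height. If $p$ continues as a good point, then $p$ is good. The bound on resumptions is used only in the next lemma.

**Lemma 5.3 (Closure).** A $U$-ready point whose $U$-children are all $U$-good is $U$-good.

*Proof.* The point has finitely many children, and each has a finite height. By collection, which $\mathsf{PA}$ proves for all formulas, these heights have a common bound. ∎

**Lemma 5.4 (Run Reducibility).** The sets $[\![T]\!]$ form a reducibility family.

*Proof.* (R1) A point whose term is such a redex continues as a point whose term is the contractum.

(R2) A point with term $\mathsf{return}\,v$ is ready and has no children.

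(R3) A point with term $\sigma(v;y.s)$ is ready. Its children have terms $s[w/y]$ with $w\in[\![N]\!]$, so they are good by assumption. Lemma 5.3 applies.

For (R4) and (R5), let $F$ be the frame in question and $U$ the type of the conclusion. We prove the following claim by induction on the height of $p^\downarrow$:

> If the term of $p$ has the form $F\langle t'\rangle$ and $p^\downarrow$ is $(M!E)$-good, then $p$ is $U$-good.

This suffices, because $t\in[\![M!E]\!]$ makes $p^\downarrow$ good whenever $p$ has term $F\langle t\rangle$. As $p^\downarrow$ is ready, there are three cases.

*The point $p^\downarrow$ delivers $\mathsf{return}\,v$, with $v\in[\![M]\!]$.* By Lemma 5.2, $p$ continues as a point with term $u[v/x]$ or $t_{\mathsf{ret}}[v/x]$. This term is in $[\![U]\!]$ by assumption, so $p$ is good.

*The point $p^\downarrow$ delivers $\sigma(v;y.s)$, and $F$ is a let-frame.* Here $\sigma:L\rightsquigarrow N$ is in $E$, $v\in[\![L]\!]$ and $U=M'!E$. By Lemma 5.2(1), $p$ is $U$-ready. For each child $q$ of $p$, the point $q^\downarrow$ is a child of $p^\downarrow$, hence good and of smaller height. So $q$ is $U$-good by the induction hypothesis. Lemma 5.3 shows that $p$ is $U$-good.

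*The point $p^\downarrow$ delivers $\sigma(v;y.s)$ at time $m'$, and $F$ is a handler frame.* We first show that $\kappa_{m'}\in[\![N\to U]\!]$. Take $w\in[\![N]\!]$ and any point with term $\kappa_{m'}\,w$. By Lemma 5.2(2), it continues as a point $q$ such that $q^\downarrow$ is a child of $p^\downarrow$. By the induction hypothesis $q$ is $U$-good, as required. Now $p$ continues as a point with term $t_\sigma[v/x,\kappa_{m'}/r]$, which is in $[\![U]\!]$ by assumption. So $p$ is good. ∎

### 5.3 The Collapse

**Theorem 5.5 (Bounded Resumption).** Let $g\ge1$ be provably total in $\mathsf{PA}$. The $g$-shot programs, of all ranks, compute exactly the provably total functions of $\mathsf{PA}$. Each of these functions is already computed by a one-shot program of rank $0$.

*Proof.* Fix $P$ and reason in $\mathsf{PA}$. Suppose that the run on $n$ is infinite and $g$-shot. By Lemmas 4.3 and 5.4, its initial term is in $[\![\mathbf 1!\emptyset]\!]$. Hence the point $(0,\diamond)$ is ready, so some $t_m$ is a result. This contradicts the infinity of the run.

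Thus $\mathsf{PA}$ proves that every run of $P$ either ends or, at some finite stage, resumes a continuation more often than $g$ allows. Consider the algorithm that simulates the run until one of these events occurs, and then outputs the ticks counted so far. It is provably total. If $P$ is $g$-shot, whether provably or not, this algorithm computes the same function as $P$.

For the converse, inspect the program built in Theorem 4.5 for $k=0$. Every operation clause, including that of the outermost handler, either ignores $r$ or contains it exactly once and applies it in the very next step. So the program is one-shot. ∎

**Corollary 5.6 (Separation).** Some program of rank $1$ computes a function that no one-shot program of any rank computes. The same holds for $g$-shot programs, for every $g$ provably total in $\mathsf{PA}$.

*Proof.* By Fact 3.3, some function is provably total in $\mathsf{ID}_1$ but not in $\mathsf{PA}$. Apply Theorems 4.5 and 5.5. ∎

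The statement concerns only input and output. It therefore excludes every translation of multi-shot into one-shot $\mathsf{HEPCF}^-$ programs, including whole-program translations that change the types.

## 6 Unrestricted Handlers and Model Checking

We now put recursion back. To have observable behavior, we also add a finite set $\mathcal O$ of *primitive* operations $o:\mathbf m\rightsquigarrow\mathbf n$. They may be performed at every computation type and do not appear in effect contexts. Handlers forward them:
$$\mathsf{with}\ h\ \mathsf{handle}\ o(v;y.s)\ \to\ o(v;y.\mathsf{with}\ h\ \mathsf{handle}\ s).$$

The *effect tree* of a closed $t::\mathbf n!\emptyset$ is defined as usual. It is the leaf $i$ if $t\twoheadrightarrow\mathsf{return}\,i$. If $t\twoheadrightarrow o(i;y.s)$, it has root $o(i)$, and its subtrees are the trees of the terms $s[j/y]$. Otherwise it is $\bot$. By *reachability* we mean the question whether $t\twoheadrightarrow\mathsf{return}\,1$.

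A type is *pure* if all effect contexts in it are empty. A term is *plain* if it contains no handlers and all types in its derivation are pure. MSO model checking is decidable for the effect trees of plain terms [10, 20].

A term has *pure recursion* if every $\mathsf{fix}$ in it has a pure type. Nothing else is restricted. The body of a recursive function may use handlers of any rank, may have free variables of any type, and may call itself under a handler. Such terms include all plain terms and all of $\mathsf{HEPCF}^-$.

### 6.1 Eliminating Handlers

In this subsection, terms are fully annotated with their types. Let $\equiv$ be the congruence generated by the well-typed instances, open or closed, of the following equations.

- **(E1)** All reduction rules except (fix).
- **(E2)** $v\equiv\lambda y.v\,y$.
- **(E3)** $F\langle\mathsf{case}(v;t_1,\dots,t_n)\rangle\equiv\mathsf{case}(v;F\langle t_1\rangle,\dots,F\langle t_n\rangle)$.
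- **(E4)** $F\langle\mathsf{do}\ x=p\ \mathsf{in}\ t\rangle\equiv\mathsf{do}\ x=p\ \mathsf{in}\ F\langle t\rangle$.
- **(E5)** For $p::M!\emptyset$, we have $p\equiv\mathsf{do}\ x=p\ \mathsf{in}\ \mathsf{return}\,x$. If also $t::N!\emptyset$, then $\mathsf{do}\ x=p\ \mathsf{in}\ t\equiv\mathsf{let}\ x=p\ \mathsf{in}\ t$.

The relation $\equiv$ is recursively enumerable and closed under substitution. The following lemma is proved in Appendix A.

**Lemma 6.1 (Soundness).** Closed computations of type $\mathbf n!\emptyset$ related by $\equiv$ have the same effect tree.

We define sets $\mathcal R_T$ of terms of type $T$ whose free variables have pure types. The set $\mathcal R_{\mathbf n}$ contains all variables and integers of type $\mathbf n$. We put $v$ in $\mathcal R_{M\to U}$ if $v\,w\in\mathcal R_U$ for all $w\in\mathcal R_M$. Finally, $\mathcal R_{M!E}$ is the least set closed under $\equiv$ that contains:

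- **(a)** $\mathsf{return}\,v$, for $v\in\mathcal R_M$;
- **(b)** $\sigma(v;y.s)$, if $\sigma:L\rightsquigarrow N$ is in $E$, $v\in\mathcal R_L$, and $s[w/y]\in\mathcal R_{M!E}$ for all $w\in\mathcal R_N$;
- **(c)** $\mathsf{case}(v;t_1,\dots,t_n)$, if all $t_i$ are in $\mathcal R_{M!E}$;
- **(d)** $\mathsf{do}\ x=p\ \mathsf{in}\ s$, if $p::L!\emptyset$ is plain and $s[w/x]\in\mathcal R_{M!E}$ for all plain $w::L$.

Every $\mathcal R_T$ is closed under $\equiv$.

**Lemma 6.2 (Pure Types).** Let $T$ be pure. Every plain term of type $T$ is in $\mathcal R_T$, and every member of $\mathcal R_T$ is equivalent to a plain term.

*Proof.* We use induction on $T$. Base types are immediate.

Let $T=M\to U$. If $v$ is plain and $w\in\mathcal R_M$, then $w\equiv w'$ with $w'$ plain. So $v\,w\equiv v\,w'\in\mathcal R_U$. Conversely, let $v\in\mathcal R_T$. A fresh variable $y$ is in $\mathcal R_M$, so $v\,y\equiv t$ with $t$ plain. By (E2), $v\equiv\lambda y.t$.

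Let $T=M!\emptyset$. A plain $p$ is equivalent to $\mathsf{do}\ x=p\ \mathsf{in}\ \mathsf{return}\,x$. This is in $\mathcal R_T$ by (a) and (d), since plain values of type $M$ are in $\mathcal R_M$. For the converse, use induction on the generation of $\mathcal R_T$. Case (a) follows from the claim for $M$, case (b) cannot occur, and case (c) is immediate. In case (d), take $w$ to be a fresh variable, and use (E5) to replace $\mathsf{do}$ by $\mathsf{let}$. ∎

**Lemma 6.3.** Let $\Delta\vdash t::T$ have pure recursion, and let $\theta(x)\in\mathcal R_{\Delta(x)}$ for all $x$. Then $t\theta\in\mathcal R_T$.

*Proof.* We use induction on the derivation. Variables, integers and applications are immediate. Abstraction uses (β). The rules for $\mathsf{return}$, for non-primitive operations and for $\mathsf{case}$ use (a), (b) and (c). For a primitive operation, (E1) gives
$$o(v;y.s)\equiv\mathsf{do}\ y=o(v;z.\mathsf{return}\,z)\ \mathsf{in}\ s,$$
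and (d) applies.

For $\mathsf{let}$ and for handlers, let $F$ be the frame after substitution. We show that $F\langle t'\rangle\in\mathcal R_T$ by induction on the generation of $t'\in\mathcal R_{M!E}$. Closure under $\equiv$ is preserved because $\equiv$ is a congruence. Cases (a) and (b) are as in the proof of Lemma 4.4, with (E1) in place of reduction. Cases (c) and (d) follow by moving $F$ inwards with (E3) and (E4).

It remains to treat $\mathsf{fix}\,x.v$, whose type is pure. Take $x$ fresh for $\theta$. By Lemma 6.2, the variable $x$ is in $\mathcal R_T$. So the induction hypothesis, for $\theta$ extended with $x\mapsto x$, gives $v\theta\in\mathcal R_T$. Lemma 6.2 yields a plain $v'$ with $v\theta\equiv v'$. Hence $\mathsf{fix}\,x.v\theta\equiv\mathsf{fix}\,x.v'$. The latter is plain, and so lies in $\mathcal R_T$. ∎

**Theorem 6.4 (Decidability).** From a closed term $t::\mathbf n!\emptyset$ with pure recursion, one can compute a closed plain term with the same effect tree. Consequently, MSO model checking is decidable for terms with pure recursion.

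*Proof.* By Lemmas 6.3 and 6.2, $t$ is equivalent to a plain term. Enumerate $\equiv$ until one is found, and replace any free variables in it by closed plain values. Lemma 6.1 shows that the effect tree is unchanged. ∎

The restriction cannot simply be dropped, since one impure $\mathsf{fix}$ suffices for undecidability. By Lemma 4.1, every primitive recursive predicate is computed by a value $c::\mathsf{Nat}\to\mathbf 2!\emptyset$ of rank $0$, with $1$ standing for true. The term
$$\big(\mathsf{fix}\,f.\lambda x.\ \mathsf{let}\ b=c\,x\ \mathsf{in}\ \mathsf{case}(b;\ \mathsf{return}\,1,\ f\,(\lambda z.\mathsf{tick}(1;y.x\,1)))\big)\ \bar0$$
returns $1$ exactly when the predicate holds of some number.

### 6.2 Decidability Without Finite Refinements

The fragment of Theorem 6.4 contains the type $\mathsf{Tick}$, which has infinitely many HEBI refinements [7, Section 6]. Finiteness of the set of refinements is therefore not necessary for decidability. Theorem 4.5 shows how large the refinements that matter can be.

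**Theorem 6.5 (Lower Bound).** Already for $\mathsf{HEPCF}^-$, no function provably total in $\Pi^1_1\text{-}\mathsf{CA}_0$ does any of the following:

1. decides reachability, or bounds the running time of an algorithm deciding it;
2. translates terms into finitary PCF, preserving and reflecting reachability;
3. bounds the size of the smallest HEBI derivation of $\vdash t:\mathsf{return}[\{1\}]$, when there is one, in terms of the size of the typed term $t$.

*Proof.* Let $P_e$ and $f_e$ be as in Corollary 4.6. The term
$$\mathsf{with}\ \{\mathsf{return}(x)\mapsto\mathsf{return}\,2,\ \ \mathsf{tick}(x;r)\mapsto\mathsf{return}\,1\}\ \mathsf{handle}\ P_e\,\bar e$$
returns $1$ if and only if $f_e(e)>0$. Let $\delta(e)$ be $0$ in this case and $1$ otherwise. If a provably total function decided reachability, then $\delta$ would be provably total. By Theorem 4.5 it would equal some $f_e$, which is absurd. An algorithm with a provably total time bound computes a provably total function, so (1) follows.

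Reachability for finitary PCF is primitive recursive, so (2) reduces to (1). The judgement in (3) is derivable exactly when $t\twoheadrightarrow\mathsf{return}\,1$ [7, Section 4]. A bound on derivations would allow exhaustive search, again contradicting (1). ∎

## 7 Back to HEB

In HEB, a computation type lists the operations performed, in order:
$$\mathsf E,\mathsf F,\mathsf G::=\mathsf{return}[M]\mid\sigma[M]\{N\to\mathsf E\},\qquad\qquad M,N::=\mathbf n\mid M\to\mathsf E.$$
We recall the rules of [7] that differ from those of Section 3.

- If $v::M$, then $\mathsf{return}\,v::\mathsf{return}[M]$.
- If $v::M$, and $t::\mathsf E$ under $y::N$, then $\sigma(v;y.t)::\sigma[M]\{N\to\mathsf E\}$.
- The type of $\mathsf{let}\ x=t\ \mathsf{in}\ u$ is the type of $t$ with its leaf $\mathsf{return}[M]$ replaced by $\mathsf G$, where $u::\mathsf G$ under $x::M$.
- $h::\mathsf{return}[M]\Rightarrow\mathsf E$ if $t_{\mathsf{ret}}::\mathsf E$ under $x::M$.
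- $h::\sigma[M]\{N\to\mathsf F\}\Rightarrow\mathsf E$ if, for some $\mathsf G$, we have $h::\mathsf F\Rightarrow\mathsf G$, and $t_\sigma::\mathsf E$ under $x::M$ and $r::N\to\mathsf G$.
- If $h::\mathsf F\Rightarrow\mathsf E$ and $t::\mathsf F$, then $\mathsf{with}\ h\ \mathsf{handle}\ t::\mathsf E$.

The system enjoys substitution, handler weakening and subject reduction. Reachability is decidable *given a derivation*, and type checking is conjectured in [7] to be decidable as well. However, one clause may be typed once for each operation it handles, at unrelated types. This lets a derivation record an entire computation.

Let $C$ be a deterministic machine with two counters $a$ and $b$, both initially zero, and two final states, $1$ and $2$. We use an operation for each non-final state $q$, and one more operation $\mathsf{succ}$. Define
$$Z=\lambda z.\mathsf{return}\,1,\qquad S(v)=\lambda z.\mathsf{succ}(v;y.\mathsf{return}\,1),\qquad\langle v,w\rangle=\lambda k.\mathsf{let}\ f=k\,v\ \mathsf{in}\ f\,w.$$
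For non-final $q$, let $\mathit{go}_q(v,w)=\lambda z.\,q(\langle v,w\rangle;y.\,y\,1)$. For final $j$, let $\mathit{go}_j(v,w)=\lambda z.\mathsf{return}\,j$.

If $q$ increments $a$ and moves to $q'$, let $B_q=\mathsf{return}\ \mathit{go}_{q'}(S(a),b)$. If $q$ moves to $q'$ when $a=0$, and otherwise decrements $a$ and moves to $q''$, let
$$B_q=\mathsf{with}\ \{\mathsf{return}(z)\mapsto\mathsf{return}\ \mathit{go}_{q'}(a,b),\ \ \mathsf{succ}(z;r)\mapsto\mathsf{return}\ \mathit{go}_{q''}(z,b)\}\ \mathsf{handle}\ a\,1.$$
Instructions on $b$ are symmetric. Finally, with $q_0$ the initial state, put
$$H=\{\mathsf{return}(x)\mapsto\mathsf{return}\,x\}\cup\{q(x;r)\mapsto\mathsf{let}\ y=x\,(\lambda a.\mathsf{return}\,\lambda b.B_q)\ \mathsf{in}\ r\,y\}_q,$$
$$t_C=\mathsf{with}\ H\ \mathsf{handle}\ \mathit{go}_{q_0}(Z,Z)\,1 .$$
The term $t_C$ contains no $\mathsf{fix}$, and its run is one-shot. The next lemma is proved in Appendix B.

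**Lemma 7.1.** If $C$ halts in state $j$, then $t_C::\mathsf{return}[\mathbf 2]$ and $t_C\twoheadrightarrow\mathsf{return}\,j$. If $t_C$ has any HEB type, then $C$ halts.

**Theorem 7.2 (Undecidability).** Typability and type checking in HEB are $\Sigma^0_1$-complete, already for closed, one-shot terms without $\mathsf{fix}$. Moreover, no always-terminating algorithm, given a term without its derivation, decides reachability correctly on all typable terms.

*Proof.* Derivations can be enumerated, and Lemma 7.1 reduces halting to both problems. An algorithm as in the second statement would separate the machines that halt in state $1$ from those that halt in state $2$. These two sets are recursively inseparable. ∎

This is consistent with the decision procedure of [7], whose input is a derivation. It shows that the size of that input has no computable bound in the size of the term. We do not address the variant of the conjecture in which variables carry type annotations.

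## 8 Related Work

### 8.1 The Expressive Power of Handlers

That a deep handler is a fold over a tree goes back to Plotkin and Pretnar [22]. Kammar, Lindley and Oury [16] proved termination in the absence of recursion. Forster et al. [12] compared handlers with other control operators under macro translations, and observed that iterated operations rule out finite models. Numerals as thunks are due to Dal Lago and Ghyselen [10], and Section 4.1 extends their idea to higher number classes. The nested exception payloads of Section 7 are in the spirit of Lillibridge [19] and Kobayashi [18].

Hillerström, Lindley and Longley [14] separate one-shot from multi-shot handlers by running time, in a language with recursion. Kobayashi and Kameyama [17] compare one-shot control operators with one another. To our knowledge, Corollary 5.6 is the first separation of the two kinds of handler by the numerical functions they define. Unlike the result of [14], it concerns the terminating calculus. With unrestricted recursion, both kinds are Turing complete.

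### 8.2 Inductive Definitions and Termination

The link between tree types and the theories $\mathsf{ID}_k$ is classical [2, 6, 15, 27], and our lower bounds rely on it. The rule (hdl-ef) also resembles the regrowth rule of Buchholz's hydras [5], which copies the context between a head and a suitable ancestor. The contrast between Theorems 4.5 and 5.5 is analogous to that between nested and unnested transfinite recursion, studied by Tait [25]. Arguing about a hypothetical infinite interaction is familiar from game semantics [8, 9]. What Section 5 adds is a reducibility predicate on the points of a run, whose logical complexity remains arithmetical at every rank.

### 8.3 Model Checking Programs with Handlers

The decidable fragments of [10, 11, 23, 24] restrict the shape or the typing of handlers, and reduce to finitary PCF by syntax-directed translations. HEB [7] restricts computations to finite protocols. Several of these systems allow recursive functions to perform handled operations, which Theorem 6.4 does not, so our fragment does not subsume them. Conversely, Theorem 6.5 shows that no translation of that kind can cover ours. The proof of Theorem 6.4 follows the pattern of normalization by evaluation [1, 4].

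## 9 Conclusion

Without recursion, the jump from finitary PCF to handlers has an exact size. Handlers alone give Peano arithmetic. Operations with effectful answers, combined with continuations resumed an unforeseeable number of times, give iterated inductive definitions, and neither ingredient suffices by itself. Handlers do not by themselves make model checking undecidable: that also takes recursion at a type mentioning a handled operation.

Two questions seem especially natural. One is the strength of handlers with polymorphic or positively recursive operation signatures, and whether bounded resumption still causes a collapse there. The other is whether pure recursion can be combined with answer-type disciplines in a single decidable fragment.

## A Proofs of Section 6

*Proof of Lemma 6.1.* We use the standard domain model, following [3, 21]. Interpret $\mathbf n$ by a discrete set $D_{\mathbf n}$, and arrows by continuous function spaces. Interpret $M!E$ by the minimal solution of
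$$D\cong\Big(D_M+\sum_{\sigma:L\rightsquigarrow N\ \in\ E\cup\mathcal O}D_L\times[D_N\to D]\Big)_\bot .$$
A frame denotes the least strict function satisfying its reduction rules, and $\mathsf{fix}$ denotes a least fixed point. Write $|t|$ for the denotation of $t$.

All reduction rules, as well as (E2) and (E3), hold by construction. In (E4) and (E5), regard both sides as functions of $|p|\in D_{M!\emptyset}$. Both are strict and continuous, commute with primitive operations, and agree on returned values. They are therefore equal, because every element is the supremum of its finite-depth truncations. So $\equiv$ preserves denotations.

It remains to show that $|t|$ is the effect tree of $t$, for closed $t::\mathbf n!\emptyset$. Define a relation $\lhd$ between elements and closed terms by induction on types. At base types it is equality. At function types, $f\lhd v$ if $f(a)\lhd v\,w$ whenever $a\lhd w$. At computation types it is the greatest relation such that $c\lhd t$ implies one of the following:

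- $c=\bot$;
- $c=\mathsf{return}\,a$ and $t\twoheadrightarrow\mathsf{return}\,v$, with $a\lhd v$;
- $c=\sigma(a,k)$ and $t\twoheadrightarrow\sigma(v;y.s)$, with $a\lhd v$, and $k(b)\lhd s[w/y]$ whenever $b\lhd w$.

The relation is preserved by expansion of $t$. Since reduction is deterministic, the set of elements related to a fixed term is closed under suprema of chains.

By induction on typing derivations, we obtain $|t|\rho\lhd t\theta$ whenever $\rho\lhd\theta$ pointwise. The case of $\mathsf{fix}$ uses fixed-point induction. For a frame $F$, apply fixed-point induction to the property of $\phi$ that $c\lhd t$ implies $\phi(c)\lhd F\langle t\rangle$. This property holds of $\bot$, is closed under suprema, and is preserved by one unfolding of the rules for $F$. The remaining cases are immediate.

Hence a closed $t$ with $|t|\ne\bot$ reduces to a result. Conversely, results have denotations different from $\bot$, and reduction preserves denotations. So $|t|$ and the effect tree have the same root. Their subtrees again come from the same closed terms, and the two trees coincide. ∎

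## B Proofs of Section 7

*Proof of Lemma 7.1.* Let $(q_i,a_i,b_i)$ be the $i$-th configuration of $C$. Put
$$p_i=\langle S^{a_i}(Z),S^{b_i}(Z)\rangle,\qquad c_i=\mathit{go}_{q_i}(S^{a_i}(Z),S^{b_i}(Z)).$$
For non-final $q_i$, direct computation gives
$$p_i\,(\lambda a.\mathsf{return}\,\lambda b.B_{q_i})\twoheadrightarrow\mathsf{return}\,c_{i+1}.\tag{$*$}$$
Hence $\mathsf{with}\ H\ \mathsf{handle}\ c_i\,1$ reduces to $\mathsf{with}\ H\ \mathsf{handle}\ c_{i+1}\,1$. So $t_C\twoheadrightarrow\mathsf{return}\,j$ if $C$ halts in state $j$.

*Halting implies typability.* Suppose that $C$ halts after $\ell$ steps. Define
$$N_0=\mathbf 1\to\mathsf{return}[\mathbf 1],\qquad N_{n+1}=\mathbf 1\to\mathsf{succ}[N_n]\{\mathbf 1\to\mathsf{return}[\mathbf 1]\}.$$
Then $Z::N_0$, and $S(v)::N_{n+1}$ whenever $v::N_n$. Put $\mathsf F_\ell=\mathsf{return}[\mathbf 2]$ and, for $i<\ell$,
$$\mathsf R_i=\mathsf{return}[\mathbf 1\to\mathsf F_{i+1}],\qquad X_i=(N_{a_i}\to\mathsf{return}[N_{b_i}\to\mathsf R_i])\to\mathsf R_i,$$
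$$\mathsf F_i=q_i[X_i]\{(\mathbf 1\to\mathsf F_{i+1})\to\mathsf F_{i+1}\}.$$

Let $v::N_{a_i}$ and $w::N_{b_i}$. Then $\langle v,w\rangle::X_i$ for $i<\ell$, and $\mathit{go}_{q_i}(v,w)::\mathbf 1\to\mathsf F_i$ for $i\le\ell$.

It follows that $B_{q_i}::\mathsf R_i$ under $a::N_{a_i}$ and $b::N_{b_i}$. This is immediate for an increment. For a test of a zero counter, only the return clause is typed. For a test of a positive counter, the $\mathsf{succ}$ clause has type $\mathsf R_i$, and the return clause needs to have some type. It does, since $\mathit{go}_{q'}(a,b)$ is typable whatever the types of $a$ and $b$.

Now $H::\mathsf F_i\Rightarrow\mathsf{return}[\mathbf 2]$, by downward induction on $i$. For $i=\ell$, use the return clause. For $i<\ell$, the clause for $q_i$ has type $\mathsf{return}[\mathbf 2]$ under $x::X_i$ and $r::(\mathbf 1\to\mathsf F_{i+1})\to\mathsf{return}[\mathbf 2]$. Since $c_0\,1::\mathsf F_0$, we obtain $t_C::\mathsf{return}[\mathbf 2]$.

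*Typability implies halting.* If $t_C$ is typable, then $c_0\,1::\mathsf F$ and $H::\mathsf F\Rightarrow\mathsf E$ for some $\mathsf F$ and $\mathsf E$. Suppose that the same holds for $c_i$, and that $q_i$ is not final.

By subject reduction, $q_i(p_i;y.\,y\,1)::\mathsf F$. Hence $\mathsf F=q_i[X]\{N\to\mathsf F'\}$, where $p_i::X$ and $N=\mathbf m\to\mathsf F'$ for a base type $\mathbf m$. Inverting the typing of $H$ gives $H::\mathsf F'\Rightarrow\mathsf G$, together with a typing of the clause for $q_i$ under $x::X$ and $r::N\to\mathsf G$.

In that clause the subterm $r\,y$ forces $y::N$. So $x\,(\lambda a.\mathsf{return}\,\lambda b.B_{q_i})$, in which $r$ does not occur free, has a type with leaf $\mathsf{return}[N]$. Substituting $p_i$ for $x$, and applying subject reduction to $(*)$, we get $c_{i+1}::N$. Therefore $c_{i+1}\,1::\mathsf F'$.

The supposition thus holds for $c_{i+1}$, with the proper subexpression $\mathsf F'$ in place of $\mathsf F$. This can happen only finitely often, so $C$ halts. ∎
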